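\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand\PP{\mathbb P}
\newcommand\R{\mathbb R}
\newcommand\CC{\mathcal C}
\newcommand\I{\mathcal I}
\renewcommand\O{\mathcal O}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\title[Prescribing the stable K\"ahler classes]{Prescribing the stable
  K\"ahler classes on manifolds with negative first Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that on a manifold with negative first Chern class, the set
  of K\"ahler classes containing a constant scalar curvature K\"ahler
  metric can approximate an arbitrary open subcone of a simplicial
  K\"ahler cone, even when every big class is K\"ahler. Already for
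  threefolds this set can be disconnected, and adding a multiple of the
  canonical class can destroy stability. We draw the corresponding
  conclusions for Hilbert and Chow stability and for the J-flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold with negative first Chern class,
and let $\CC(X)$ be the cone of K\"ahler classes that contain a constant
scalar curvature K\"ahler (cscK) metric. This cone contains the
canonical class $K_X$ by the theorem of Aubin and Yau \cite{Au,Ya}, and
it is open by a theorem of LeBrun and Simanca \cite{LS}. It was once
expected to be the whole K\"ahler cone. Ross \cite{Ro} disproved this,
using a curve of negative self-intersection on a product of curves.

This leaves the problem of saying what $\CC(X)$ looks like. Existence of
a cscK metric is now known to be equivalent to properness of the Mabuchi
functional \cite{CC}, and for polarisations to uniform K-stability (see
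\cite{Tr} and the references there). These criteria concern one class at
a time and do not describe the shape of $\CC(X)$.

On surfaces there is evidence for a simple picture. If there are no
negative curves, so that every big class is K\"ahler, then every
K\"ahler class is cscK \cite{SW,CC}. In general the classes in which the
J-flow converges, all of which are cscK, form a star-shaped
neighbourhood of $K_X$ \cite{SD}. The unstable classes of \cite{Ro,PR}
lie near the boundary of the K\"ahler cone. So one might hope that
$\CC(X)$ is always connected, that stability improves as one moves
towards $K_X$, and that the original expectation is correct when every
big class is K\"ahler.

We prove that all three statements are false in higher dimensions, and
that in fact any shape can be approximated. Let $\Delta\subset\R^\rho$
be the open simplex $\{x_i>0,\ \sum x_i=1\}$, where $\rho\ge2$. Our main
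result is the following. \vspace{.2cm}

{\bf Theorem \ref{thm:main}. }{\it Let $S$ and $U$ be disjoint compact
subsets of $\Delta$. There is a simply connected projective manifold $X$
with negative first Chern class, and a basis $H_1,\dots,H_\rho$ of
$H^2(X,\mathbb Q)$, such that $L_x=\sum x_iH_i$ has the following
properties.
\begin{enumerate}
\item $L_x$ is K\"ahler if and only if it is big, if and only if all
  $x_i>0$.
\item If $x\in S$ then $L_x$ contains a cscK metric.
\item If $x\in U$ then $L_x$ contains no cscK metric, and it is slope
  unstable when $x$ is rational.
\end{enumerate}}\vspace{.2cm}

For example $\CC(X)$ can have arbitrarily many connected components when
$b_2(X)=2$. In this theorem the dimension of $X$ is large and the
position of $K_X$ is not prescribed. By allowing $b_2$ to grow we can
remove either of these restrictions. \vspace{.2cm}

{\bf Theorem \ref{thm:canonical}. }{\it Let $S$ and $U$ be disjoint
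compact subsets of $\Delta$ and let $\kappa\in\Delta\setminus U$ be
rational. There is a projective manifold $X$ with negative first Chern
class and a linear map $\Pi\colon H^2(X,\R)\to\R^\rho$, taking the
K\"ahler cone onto $\R_{>0}^\rho$ and $K_X$ to a multiple of $\kappa$,
such that $\Pi(\CC(X))$ contains $S$ and is disjoint from $U$.}
\vspace{.2cm}

{\bf Theorem \ref{thm:threefold}. }{\it Every non-empty finite
simplicial complex is homeomorphic to a retract of $\CC(X)$ for some
projective threefold $X$ with negative first Chern class. Moreover $X$
has a class $L\in\CC(X)$ such that $L+tK_X\notin\CC(X)$ for some $t>0$.}
\vspace{.2cm}

The proofs begin with a reduction to intersection numbers. Given an
ample class $\chi$ on a manifold $Y$, we take a double cover whose
canonical class is a large multiple of $\chi$. Stability on the cover is
then governed by the inequalities of Lejmi-Sz\'ekelyhidi \cite{LSz},
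which compare a ``slope'' of each subvariety of $Y$ with that of $Y$.
One direction is a theorem of G.~Chen \cite{Ch}, and the other uses the
slope stability of Ross-Thomas \cite{RT1,RT2}.

Now suppose that $Y$ has nearly the same intersection numbers, up to
scale, as a product of projective spaces. By the Cauchy-Schwarz
inequality, a projective space $V\subset Y$ of suitable dimension and
multidegree destabilises only the classes in a small neighbourhood of a
chosen point of $\Delta$. We cover $U$ by such neighbourhoods. The main
task is to find a manifold $Y$ that contains all of these subvarieties
and has no other subvariety destabilising a class in $S$. We do this in
Section \ref{sec:main} with complete intersections of Fermat type. In
Section \ref{sec:three} the same role is played by a curve on which many
points have been blown up. Section \ref{sec:flow} compares the results
with what is known about the J-flow.

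Branched covers were used to produce cscK metrics and stable varieties
in \cite{ADS,DP}, and slope stability with a twisting class is due to
Stoppa \cite{St}. That instability appears near contractions is an idea
from \cite{Ro,PR}. The use of Cramer's rule on equations of Fermat type
is borrowed from work on ample cotangent bundles \cite{BD}.
\vspace{.1cm}

{\bf Notation } We work over $\mathbb C$. All the manifolds we construct
have $h^{2,0}=0$. We therefore identify $H^2(\,\cdot\,,\R)$ with the
space of $\R$-divisors modulo numerical equivalence, and K\"ahler
classes with ample classes. Pullbacks are usually omitted. Subvarieties
are reduced, irreducible and of positive dimension. Standard facts about
positivity can be found in \cite{La}.

\section{Slope stability and J-stability}\label{sec:slope}

We use the following obstruction to cscK metrics.

\begin{thm}[Donaldson, Ross-Thomas]\label{thm:slope}
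  Let $L$ be a rational ample class on a projective manifold $X$ of
  dimension $n$. Let $\widehat X\to X$ be the blowup of a subscheme,
  with exceptional divisor $E$. Suppose that $\widehat X$ is smooth,
  that $L-\epsilon E$ is ample for some rational $\epsilon>0$, and that
  \begin{equation}\label{eq:F}
    \int_0^\epsilon\Big(n(K_{\widehat X}+E).(L-tE)^{n-1}
    -\frac{nK_X.L^{n-1}}{L^n}(L-tE)^n\Big)dt<0.
  \end{equation}
  Then $(X,L)$ is slope unstable. Hence it is not K-semistable, it is
  neither asymptotically Hilbert nor asymptotically Chow semistable, and
  $L$ contains no cscK metric.
\end{thm}
\begin{proof}
  By Riemann-Roch on $\widehat X$, \eqref{eq:F} is the failure of the
  slope inequality for this subscheme. For the consequences see
  \cite{RT2} (4.18) and \cite{Do2}, or \cite{Ro} Section 2.
\end{proof}

\subsection*{J-stability}

For the rest of this section $Y$ is a projective manifold of dimension
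$n\ge3$ with $h^{2,0}=0$, and $\chi$ is a fixed rational ample class.
For an ample class $L$ and a subvariety $W$ of dimension $p$, put
$$s(W,L)=\frac{p\,\chi.L^{p-1}.W}{L^p.W},\qquad c(L)=s(Y,L).$$
Thus the slope $s(W,L)$ is the derivative of $\log(L^p.W)$ in the
direction $\chi$. The formula for $c(L)$ makes sense whenever $L^n>0$.

\begin{defn}
  An ample class $L$ is {\bf J-stable} if $\sup_{W\ne Y}s(W,L)<c(L)$. We
  call a nef and big class $L$ {\bf J-unstable} if either it is not
  ample, or it is ample and $s(W,L)>c(L)$ for some smooth subvariety
  $W$.
\end{defn}

\begin{thm}[G.~Chen]\label{thm:chen}
  Suppose that $K_Y$ is a positive multiple of $\chi$. Then every
  J-stable class contains a cscK metric.
\end{thm}
\begin{proof}
  By \cite{Ch} Theorem 1.1, J-stability implies that the functional
  $\mathcal J_\chi$ is coercive. Then so is the Mabuchi functional, and
  a cscK metric exists by \cite{CC}. This deduction is made in the
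  introduction of \cite{Ch}.
\end{proof}

\begin{lem}\label{lem:unstable}
  Let $L$ be J-unstable. Then there is a smooth blowup $\pi\colon
  \widehat Y\to Y$ of a subscheme, with exceptional divisor $E$, and a
  rational $\epsilon>0$, such that $L-\epsilon E$ is ample and
  $\int_0^\epsilon G_L(t)dt<0$. Here
  $$G_L(t)=n\chi.(L-tE)^{n-1}-c(L)(L-tE)^n.$$
\end{lem}
\begin{proof}
  Note that $G_L(0)=0$. If $L$ is ample, blow up a smooth subvariety $W$
  with $s(W,L)>c(L)$, of dimension $p$ and codimension $q$. As in
  \cite{LSz},
  $$G_L(t)=\binom nq(L^p.W)\big(c(L)-s(W,L)\big)t^q+O(t^{q+1}),$$
  so any small $\epsilon$ will do.

  Suppose that $L$ is not ample. By Nakamaye's theorem for real divisors
  \cite{Bi}, its augmented base locus $Z\neq\emptyset$ is the union of
  the subvarieties on which $L$ is not big. In particular $L$ is not big
  on any component of $Z$. Write $L$ as the sum of an ample class and a
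  $\mathbb Q$-divisor with stable base locus $Z$, and resolve the base
  ideal of a multiple of the latter by blowups over $Z$. This gives a
  smooth $\widehat Y$ and an effective divisor $E$ with $\pi(E)=Z$, such
  that $A=L-t_0E$ is ample for some $t_0>0$. After replacing $E$ by a
  multiple, $\pi$ is the blowup of the ideal $\pi_*\O(-E)$.

  Let $d$ be the largest numerical dimension of $L$ on a component of
  $Z$, attained on $Z'$ say. Numerical dimension is preserved by
  surjective pullback and does not increase under restriction, so
  $E.L^j.A^{n-1-j}=0$ for $j>d$. On the other hand $d<\dim Z'$, so
  $\chi.L^d$ is numerically non-zero on $Z'$. As some component of $E$
  maps onto $Z'$, we get $E.\chi.L^d.A^{n-2-d}>0$. Now
  $$\tfrac1nG_L'(t)=c(L)\,E.(L-tE)^{n-1}-(n-1)\,E.\chi.(L-tE)^{n-2}.$$
  Substitute $L-tE=(1-t/t_0)L+(t/t_0)A$. For small $t>0$ the first term
  is $O(t^{n-1-d})$, and the term subtracted is at least a positive
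  multiple of $t^{n-2-d}$. So $G_L'(t)<0$, and again any small
  $\epsilon$ will do.
\end{proof}

\subsection*{Branched covers}

We record two standard facts.

\begin{lem}\label{lem:cover}
  Let $f\colon X\to Y$ be a cyclic cover, totally ramified along a
  smooth ample divisor $B$ and unramified elsewhere. Then
  $\pi_1(X)\cong\pi_1(Y)$, and $f^*$ is an isomorphism on
  $H^2(\,\cdot\,,\mathbb Q)$ which identifies the ample cones and the
  big cones.
\end{lem}
\begin{proof}
  The reduced ramification divisor $R\cong B$ is ample. By the Lefschetz
  theorem $\pi_1(X)\cong\pi_1(R)\cong\pi_1(Y)$, and $H^2(X,\mathbb Q)$
  injects into $H^2(R,\mathbb Q)$. The covering group fixes $R$
  pointwise, so it acts trivially on $H^2(X,\mathbb Q)$. Finally a class
  is ample, or big, if and only if its pullback by $f$ is.
\end{proof}

\begin{lem}\label{lem:bertini}
  Let $V$ be a disjoint union of smooth subvarieties of dimension at
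  most $p$ in a projective manifold $P$. Let $D$ be a divisor, and take
  a space of sections that generates $\I_V(D)$. If $\dim P-r\ge2p$, then
  $r$ general members of this space meet transversally.
\end{lem}
\begin{proof}
  Away from $V$ this is Bertini's theorem. Along $V$ the sections
  generate the twisted conormal bundle. So $r$ general ones are
  dependent on a subset of $V$ of codimension at least $\dim
  P-p-r+1>p$, which must be empty.
\end{proof}

The next theorem converts J-stability into a statement about cscK
metrics.

\begin{thm}\label{thm:transfer}
  Let $U$ be a compact set of J-unstable classes on $Y$. There is a
  double cover $X\to Y$, branched along a smooth ample divisor, such
  that:
  \begin{enumerate}
  \item $K_X$ is a positive multiple of $\chi$;
  \item every J-stable class on $Y$ pulls back to an element of
    $\CC(X)$;
  \item no class in $U$ pulls back to an element of $\CC(X)$, and the
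    rational ample classes in $U$ are slope unstable on $X$.
  \end{enumerate}
\end{thm}
\begin{proof}
  By Lemma \ref{lem:unstable} and compactness, $U$ is covered by
  finitely many bounded open sets $U_i$, each with data $(\widehat
  Y_i,E_i,\epsilon_i)$, such that for all $L\in U_i$ the class
  $L-\epsilon_iE_i$ is ample and $\int_0^{\epsilon_i}G_L\le-\delta$.
  Here $\delta>0$ is fixed.

  For $m$ large and divisible, let $X$ be the double cover branched
  along a general $B\in|2(m\chi-K_Y)|$. Then $K_X=m\chi$. A subvariety
  of $X$ has the same slope as its image in $Y$, so (2) follows from
  Theorem \ref{thm:chen}.

  By Bertini's theorem the pullback of $B$ to each $\widehat Y_i$ is
  smooth. So $X\times_Y\widehat Y_i$ is smooth, and by flatness it is
  the blowup of a subscheme of $X$. Its canonical class is $K_{\widehat
  Y_i}-K_Y+m\chi$. Hence the left side of \eqref{eq:F} equals
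  $$2m\int_0^{\epsilon_i}G_L(t)dt+
  2n\int_0^{\epsilon_i}(K_{\widehat Y_i}-K_Y+E_i).(L-tE_i)^{n-1}dt.$$
  The second term is bounded on $U_i$, independently of $m$. So for
  $m\gg0$ every rational ample class in $\bigcup U_i$ is slope unstable
  on $X$. Since $\CC(X)$ is open \cite{LS}, it is disjoint from $\bigcup
  U_i$.
\end{proof}

\section{Prescribing the stable classes}\label{sec:main}

Fix disjoint compact sets $S,U\subset\Delta$, which we may assume are
non-empty. We first separate them by inequalities of a special form. Put
$\sigma(x)=\sum_i1/x_i$.

\begin{lem}\label{lem:caps}
  There are finitely many linear forms $\ell_j(x)=\sum_id_{ji}x_i$ with
  positive integer coefficients, and rational numbers $t_j>0$, such that
  \begin{enumerate}
  \item if $x\in S$ then $\sigma(x)\ell_j(x)>t_j$ for all $j$;
  \item if $x\in U$ then $\sigma(x)\ell_j(x)<t_j$ for some $j$.
  \end{enumerate}
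\end{lem}
\begin{proof}
  Let $u\in U$ and $\ell(x)=\sum_ix_i/u_i^2$. By the Cauchy-Schwarz
  inequality $\sigma(x)\ell(x)\ge\sigma(u)^2$ on $\Delta$, with equality
  only at $x=u$. So there is a rational $t$ with
  $\sigma(u)\ell(u)<t<\min_S\sigma\ell$. This remains true when $\ell$
  is replaced by a nearby rational form, and we can then scale $\ell$
  and $t$ to clear denominators. Finitely many of the open sets
  $\{\sigma\ell<t\}$ cover $U$.
\end{proof}

Fix an integer $C\ge\max_jt_j$ and put $e=2C+2$. Let
$\kappa=(1,1/e,\dots,1/e)\in\R^\rho$, and write
$$\mu_i=\mu_i(x)=\kappa_i/x_i,\qquad \mu=\min_{x\in S}\min_i\mu_i(x)>0.$$
Choose a positive integer $N$ such that the numbers
$p_j=Nt_j/\ell_j(\kappa)$ are integers and
\begin{equation}\label{eq:N}
  N\mu\ge\mu_1(x)\quad\text{for all }x\in S.
\end{equation}
Since $\ell_j(\kappa)\ge1$ we have $p_j\le CN$. Now set
$$r=2CN,\qquad M=N+r,\qquad Q=eN,\qquad n=N+(\rho-1)Q,$$
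and consider the product
$$P=\PP^M\times(\PP^Q)^{\rho-1},$$
which has dimension $n+r$. Let $H_1,\dots,H_\rho$ be the hyperplane
classes of the factors. Put $L_x=\sum x_iH_i$, $\chi=L_\kappa$ and
$T=\sum H_i$. The slope of $\PP^N\times(\PP^Q)^{\rho-1}\subset P$ with
respect to $L_x$ is
\begin{equation}\label{eq:c0}
  c_0(x)=N\mu_1+Q\sum_{i\ge2}\mu_i=N\sigma(x).
\end{equation}

Map $\PP^{p_j}$ to the $i$-th factor of $P$ by general forms of degree
$d_{ji}$. Since $Q>M>2\max p_j$, this gives embeddings with disjoint
images $V_j\subset P$. We have
\begin{equation}\label{eq:V}
  s(V_j,L_x)=\frac{p_j\ell_j(\kappa)}{\ell_j(x)}=\frac{Nt_j}{\ell_j(x)}.
\end{equation}
By Lemma \ref{lem:caps} these slopes are all less than $c_0(x)$ when
$x\in S$, and one of them is greater than $c_0(x)$ when $x\in U$.

Let $V=\bigcup V_j$ and fix $k_0\ge1$ such that $\I_V(k_0T)$ is globally
generated. Let $z_0,\dots,z_M$ be coordinates on $\PP^M$. For each
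$k\ge1$ take an $r\times(M+1)$ matrix $a=(a_{hl})$ of general sections
of $\I_V(k_0T)$, and define
$$Y=Y_k=\Big\{\sum_{l=0}^Ma_{hl}z_l^k=0\ \text{ for }h=1,\dots,r\Big\}
\subset P.$$
Thus $Y$ contains $V$. From now on only $k$ and the matrix $a$ will
vary.

\begin{lem}\label{lem:Y}
  The variety $Y$ is smooth and simply connected of dimension $n$, and
  $H_1,\dots,H_\rho$ is a basis of $H^2(Y,\mathbb Q)$. The class $L_x$
  is ample on $Y$ if and only if it is big, if and only if all $x_i>0$.
  The locus in $Y\setminus V$ where $a$ has rank at most $r-q$ has
  dimension at most $n-q(N+q)$.
\end{lem}
\begin{proof}
  The sections $\sum_la_lz_l^k$, with $a_l\in H^0(\I_V(k_0T))$, generate
  $\I_V(k_0T+kH_1)$. As $n>2\max p_j$, Lemma \ref{lem:bertini} shows
  that $Y$ is obtained from $P$ by successively taking smooth ample
  divisors. The first statement follows from the Lefschetz theorem.

  If all $x_i>0$ then $L_x$ is ample. Since $r<\min(M,Q)$, every fibre
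  of the projection from $Y$ that forgets the $i$-th factor has positive
  dimension. So $Y$ is covered by curves on which only $H_i$ has
  non-zero degree, and a big class must have $x_i>0$.

  At a point $y\in P\setminus V$, evaluation maps the space of possible
  $a$ onto the space of $r\times(M+1)$ matrices. Those matrices that
  kill the vector $(z_l^k)$ and have rank at most $r-q$ form a subset of
  codimension $r+q(M-r+q)$. Counting dimensions gives the last statement
  for general $a$.
\end{proof}

We must now control every subvariety $W\subset Y$. If $\dim W=p$, then
for each multi-index $m=(m_1,\dots,m_\rho)$ with $\sum m_i=p$ we put
$$w_m=H_1^{m_1}\cdots H_\rho^{m_\rho}.W\ge0.$$
When $m_1\ge1$, let $m(i)$ be the multi-index obtained from $m$ by
subtracting $1$ from $m_1$ and then adding $1$ to $m_i$. Thus $m(1)=m$.

\begin{lem}\label{lem:cramer}
  Suppose that $a$ has rank $r-q$ at the general point of $W$. If
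  $m_1>N+q$ then
  $$w_m\le\frac{rk_0}{k}\sum_{i=1}^\rho w_{m(i)}.$$
\end{lem}
\begin{proof}
  We may assume $w_m>0$. Cut $W$ by $m_i$ general members of $|H_i|$ for
  each $i\ge2$, and by $m_1-1$ hypersurfaces $\sum_lb_{hl}z_l^k=0$,
  where $b$ is a general constant matrix. These linear systems are base
  point free, so the result is an effective $1$-cycle $\Gamma$ with
  $$H_i.\Gamma=k^{m_1-1}w_{m(i)}\quad\text{for all }i.$$

  We claim that the rows of $a$ and $b$ together have rank $M$ at the
  general point of each component of $\Gamma$. Consider the variety of
  pairs consisting of a point $y\in W$ and a choice of cutting equations
  vanishing at $y$. It is a vector bundle over $W$, so it is
  irreducible. At a general $y$ the rows of $a$ span a subspace of
  codimension $N+q$ in the $M$-dimensional space of linear forms
  vanishing on $(z_l^k)$. The rows of $b$ range freely over the latter
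  space, and there are $m_1-1\ge N+q$ of them. So the rank is $M$
  outside a proper closed subset of the variety of pairs. This subset
  meets a general $\Gamma$ in finitely many points, which proves the
  claim.

  Let $\Gamma'$ be a component of $\Gamma$, and choose $M$ rows that are
  independent at its general point. Say $r'\le r$ of them come from $a$.
  Their maximal minors are sections of $\O(r'k_0T)$, not all zero on
  $\Gamma'$. By Cramer's rule they define the same rational map from
  $\Gamma'$ to $\PP^M$ as the sections $z_l^k$, which have no common
  zero. Therefore $kH_1.\Gamma'\le rk_0T.\Gamma'$. Summing over the
  components of $\Gamma$ proves the lemma.
\end{proof}

\begin{thm}\label{thm:J}
  For $k\gg0$ the class $L_x$ on $Y_k$ is J-stable for all $x\in S$ and
  J-unstable for all $x\in U$.
\end{thm}
\begin{proof}
  The class of $Y_k$ in $P$ is $k^r(H_1+k_0T/k)^r$. So by
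  \eqref{eq:c0}, $c(L_x)\to c_0(x)$ as $k\to\infty$, uniformly on $S\cup
  U$. It now follows from \eqref{eq:V}, Lemma \ref{lem:caps} and
  compactness that for $k\gg0$ every $x\in U$ has $s(V_j,L_x)>c(L_x)$
  for some $j$.

  Let $x\in S$ and let $W\ne Y$ be a subvariety of dimension $p$. It is
  enough to show that $s(W,L_x)\le c_0(x)-\delta$ for all large $k$,
  where $\delta>0$ and the bound on $k$ are independent of $W$ and $x$.
  If $W\subset V_j$ then $s(W,L_x)=(p/p_j)s(V_j,L_x)$, and this holds by
  \eqref{eq:V} and Lemma \ref{lem:caps}.

  So suppose that $W\not\subset V$, and let $r-q$ be the rank of $a$ at
  its general point. Differentiating $L_x^p.W=p!\sum_mw_mx^m/m!$ in the
  direction $\kappa$ gives
  \begin{equation}\label{eq:average}
    s(W,L_x)=\sum_m\lambda_m\sum_im_i\mu_i,\qquad\text{where }
    \lambda_m=\frac{p!\,w_mx^m}{m!\,(L_x^p.W)}.
  \end{equation}
  The weights $\lambda_m$ are non-negative and sum to $1$. If $m_1>N+q$
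  then Lemma \ref{lem:cramer} gives
  $$\lambda_m\le\frac{nrk_0}{k}\sum_i\frac{x_1}{x_i}\lambda_{m(i)}.$$
  So these multi-indices contribute $O(1/k)$ to \eqref{eq:average}, with
  a constant independent of $W$ and of $x\in S$.

  Any other $m$ with $\lambda_m>0$ has $m_1\le N+q$, and $m_i\le Q$ for
  $i\ge2$. These upper bounds add up to $n+q$, whereas $\sum m_i=p$.
  Hence
  $$\sum_im_i\mu_i\le c_0(x)+q\mu_1-(n+q-p)\mu.$$
  If $q=0$ this is at most $c_0(x)-\mu$, because $p<n$. If $q\ge1$ then
  $n-p\ge qN$ by Lemma \ref{lem:Y}, and \eqref{eq:N} gives the same
  bound. Thus $s(W,L_x)\le c_0(x)-\mu+O(1/k)$, as required.
\end{proof}

\begin{thm}\label{thm:main}
  Let $S$ and $U$ be disjoint compact subsets of $\Delta$. There is a
  simply connected projective manifold $X$ with negative first Chern
  class, and a basis $H_1,\dots,H_\rho$ of $H^2(X,\mathbb Q)$, such that
  $L_x=\sum x_iH_i$ has the following properties.
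  \begin{enumerate}
  \item $L_x$ is K\"ahler if and only if it is big, if and only if all
    $x_i>0$.
  \item If $x\in S$ then $L_x$ contains a cscK metric.
  \item If $x\in U$ then $L_x$ contains no cscK metric, and it is slope
    unstable when $x$ is rational.
  \end{enumerate}
\end{thm}
\begin{proof}
  Take $Y$ as in Theorem \ref{thm:J} and let $X$ be the double cover
  given by Theorem \ref{thm:transfer}. This gives (2) and (3). The
  remaining statements follow from Lemmas \ref{lem:Y} and
  \ref{lem:cover}.
\end{proof}

\begin{cor}
  On this manifold, the polarisations proportional to $L_x$ are
  asymptotically Hilbert and Chow stable for rational $x\in S$. For
  rational $x\in U$ they are neither asymptotically Hilbert nor
  asymptotically Chow semistable.
\end{cor}
\begin{proof}
  The automorphism group of $X$ is finite, so a cscK metric implies
  asymptotic stability by \cite{Do1}. The second statement is part of
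  Theorem \ref{thm:slope}.
\end{proof}

\begin{rmk}
  Take $\rho=2$, and let $S$ and $U$ be finite sets whose points
  alternate along the interval $\Delta$. Then $\CC(X)$ has at least
  $|S|$ connected components. Yet $b_2(X)=2$ and every effective divisor
  on $X$ is nef, so $X$ has no non-trivial birational contraction to a
  normal projective variety.
\end{rmk}

\section{Threefolds and the canonical class}\label{sec:three}

Our second construction works in every dimension $n\ge3$. Let $Z$ be a
projective manifold of dimension $n$ with $h^{2,0}=0$ and let $\kappa$
be a rational ample class. Write $s_Z$ and $c_Z$ for the slopes on $Z$
defined using $\kappa$. For a curve $\Gamma\subset Z$ and an ample class
$\alpha$, put
$$\psi_\Gamma(\alpha)=c_Z(\alpha)\,\frac{\alpha.\Gamma}{\kappa.\Gamma}.$$
The curve destabilises $\alpha$ when $\psi_\Gamma(\alpha)<1$. We show
that by blowing up points of $\Gamma$ this threshold can be raised to
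any rational number less than $n-1$.

\begin{thm}\label{thm:blowup}
  Let $S$ and $U$ be compact sets of ample classes on $Z$. Suppose that
  there are $\delta>0$, finitely many disjoint smooth curves $\Gamma_j$,
  and rational numbers $1<\lambda_j<n-1$, such that:
  \begin{enumerate}
  \item[(a)] $s_Z(W,\alpha)\le c_Z(\alpha)-\delta$ for all $\alpha\in S$
    and all subvarieties $W\ne Z$;
  \item[(b)] if $\alpha\in S$ then $\psi_{\Gamma_j}(\alpha)>\lambda_j$
    for all $j$;
  \item[(c)] if $\alpha\in U$ then $\psi_{\Gamma_j}(\alpha)<\lambda_j$
    for some $j$.
  \end{enumerate}
  Then there is a projective manifold $X$ with negative first Chern
  class, and a generically finite map $g\colon X\to Z$, such that
  $\Pi=g_*/\deg g$ has the following properties. It takes $K_X$ to a
  multiple of $\kappa$, the set $\Pi(\CC(X))$ is disjoint from $U$, and
  there is a continuous map $\tau\colon S\to\CC(X)$ with
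  $\Pi\circ\tau=\mathrm{id}$.
\end{thm}
\begin{proof}
  For $d\gg0$, Lemma \ref{lem:bertini} gives a smooth divisor containing
  all the $\Gamma_j$ in the $d$-th multiple of a fixed ample linear
  system. Let $Z_d\to Z$ be the cyclic cover of degree $d$ branched
  along it. By Lemma \ref{lem:cover} we can identify classes on $Z_d$
  with classes on $Z$. The reduced preimage of $\Gamma_j$ maps
  isomorphically to $\Gamma_j$, and we give it the same name. So
  (a)--(c) hold on $Z_d$. The degrees $\alpha.\Gamma_j$ are unchanged,
  while top intersection numbers are multiplied by $d$.

  Let $Y$ be the blowup of $Z_d$ at $k$ distinct points of each
  $\Gamma_j$. Denote the exceptional divisors by $E_{j1},\dots,E_{jk}$
  and the strict transform of $\Gamma_j$ by $\widetilde\Gamma_j$. Put
  $$\theta_j=\frac{\lambda_j-1}{n-2}\in(0,1),\qquad
  b_j=\frac{\theta_j\,\kappa.\Gamma_j}{k},\qquad
  \chi=\kappa-\sum_{j,i}b_jE_{ji}.$$
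  By (b) we can fix $\eta>0$ such that
  \begin{equation}\label{eq:eta}
    \psi_{\Gamma_j}(\alpha)\ge(1+\eta)\lambda_j
    =(1+\eta)\big(1-\theta_j+(n-1)\theta_j\big)
  \end{equation}
  for all $j$ and all $\alpha\in S$. For $\alpha\in S$ define
  $$\tau(\alpha)=\alpha-\frac{(1+\eta)(n-1)}{c_Z(\alpha)}
  \sum_{j,i}b_jE_{ji}.$$
  We have $\chi.\widetilde\Gamma_j=(1-\theta_j)\kappa.\Gamma_j>0$, and
  \eqref{eq:eta} says that
  \begin{equation}\label{eq:curve}
    c_Z(\alpha)\,\tau(\alpha).\widetilde\Gamma_j\ge
    (1+\eta)\,\chi.\widetilde\Gamma_j.
  \end{equation}

  \emph{The choice of $d$.} Consider the classes $L=\alpha-\sum
  a_{ji}E_{ji}$ with
  $$\alpha\in S\cup U,\qquad a_{ji}\ge0,\qquad
  \sum_ia_{ji}\le\alpha.\Gamma_j.$$
  These include $\tau(S)$. They also include the set $\widetilde U$ of
  all nef classes with $\alpha\in U$, which is therefore compact. For
  such $L$,
  $$L^n=d\,\alpha^n-\sum a_{ji}^n,\qquad
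  \chi.L^{n-1}=d\,\kappa.\alpha^{n-1}-\sum b_ja_{ji}^{n-1},$$
  where the products on the right are taken on $Z$. Both sums are
  bounded independently of $d$ and $k$. So for large $d$ we have $L^n>0$
  and $c(L)=c_Z(\alpha)+O(1/d)$, uniformly in $k$. Using (c) and
  compactness, we fix $d$ so that
  \begin{align}
    c(L)&>\max\Big\{c_Z(\alpha)-\frac\delta2,\
    \frac{c_Z(\alpha)}{1+\eta}\Big\}
    &&\text{if }\alpha\in S,\label{eq:dS}\\
    c(L)\,\alpha.\Gamma_j&<\lambda_j\,\kappa.\Gamma_j\ \text{ for some }j
    &&\text{if }\alpha\in U.\label{eq:dU}
  \end{align}

  \emph{The choice of $k$.} Fix a very ample divisor $A$ on $Z_d$ such
  that $\I_{\cup\Gamma_j}(A)$ is globally generated. Let $W\subset Y$ be
  a subvariety of dimension $p$ that lies in no $E_{ji}$ and is not one
  of the $\widetilde\Gamma_j$. Let $W'$ be its image in $Z_d$ and
  $m_{ji}$ the multiplicities of $W'$ at the points blown up. Then
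  $m_{ji}\le A^p.W'$. If $p=1$ we have the stronger bound $\sum
  m_{ji}\le A.W'$, because some member of $|A|$ contains
  $\bigcup\Gamma_j$ but not $W'$. In either case
  $$k^{-p}\sum_{j,i}m_{ji}=O(1/k)\,A^p.W'.$$

  The coefficients of the $E_{ji}$ in $\chi$ and $\tau(\alpha)$ are
  $O(1/k)$. So any product of $p$ of these classes on $W$ differs from
  the corresponding product of $\kappa$ and $\alpha$ on $W'$ by a factor
  $1+O(1/k)$, uniformly in $W$ and in $\alpha\in S$. Both $\chi$ and
  $\tau(\alpha)$ are ample on each $E_{ji}$ and each
  $\widetilde\Gamma_j$. So for $k\gg0$ they are ample, by the
  Nakai-Moishezon criterion for real divisors. Moreover, by (a),
  $$s(W,\tau(\alpha))\le c_Z(\alpha)-\delta/2$$
  for every $W\ne Y$ as above. We fix such a $k$.

  \emph{Stability.} A $p$-dimensional subvariety of $E_{ji}$ has slope
  $pb_j/a_{ji}$ with respect to $\alpha-\sum a_{ji}E_{ji}$. For
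  $\tau(\alpha)$ this is at most $c_Z(\alpha)/(1+\eta)$. By
  \eqref{eq:curve} the same bound holds for the slope of
  $\widetilde\Gamma_j$. So $\tau(\alpha)$ is J-stable by \eqref{eq:dS}.

  \emph{Instability.} Every $L\in\widetilde U$ is nef and big. Suppose
  that it is not J-unstable. Then it is ample, and none of the smooth
  subvarieties $E_{ji}$ and $\widetilde\Gamma_j$ has slope greater than
  $c(L)$. That is,
  $$c(L)a_{ji}\ge(n-1)b_j,\qquad
  c(L)\Big(\alpha.\Gamma_j-\sum_ia_{ji}\Big)\ge
  (1-\theta_j)\kappa.\Gamma_j.$$
  For each $j$, adding these $k+1$ inequalities gives
  $c(L)\alpha.\Gamma_j\ge\lambda_j\kappa.\Gamma_j$. This contradicts
  \eqref{eq:dU}.

  Finally let $X$ be the double cover of $Y$ given by applying Theorem
  \ref{thm:transfer} to $\widetilde U$. Every class on $X$ has the form
  $\alpha-\sum a_{ji}E_{ji}$, and $\Pi$ sends it to $\alpha$. The
  theorem follows.
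\end{proof}

\begin{thm}\label{thm:canonical}
  Let $S$ and $U$ be disjoint compact subsets of $\Delta$ and let
  $\kappa\in\Delta\setminus U$ be rational. There is a projective
  manifold $X$ with negative first Chern class and a linear map
  $\Pi\colon H^2(X,\R)\to\R^\rho$, taking the K\"ahler cone onto
  $\R_{>0}^\rho$ and $K_X$ to a multiple of $\kappa$, such that
  $\Pi(\CC(X))$ contains $S$ and is disjoint from $U$.
\end{thm}
\begin{proof}
  Let $Z=(\PP^N)^\rho$, and identify $H^2(Z,\R)$ with $\R^\rho$ using
  the hyperplane classes. Represent $x$ and $\kappa$ by products of
  Fubini-Study forms. The eigenvalues of the second with respect to the
  first are the numbers $\kappa_i/x_i$, each repeated $N$ times. So
  $c_Z(x)=N\sum\kappa_i/x_i$, and the trace on any proper subspace of a
  tangent space is at most $c_Z(x)-\min_i\kappa_i/x_i$. Integrating over
  $W$ gives (a).

  For $u\in U$ let $\ell(x)=\sum\kappa_ix_i/u_i^2$. By the
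  Cauchy-Schwarz inequality, the function
  $$\phi(x)=\Big(\sum_i\frac{\kappa_i}{x_i}\Big)
  \frac{\ell(x)}{\ell(\kappa)}$$
  attains its minimum on $\Delta$ only at $u$. The minimum is
  $(\sum\kappa_i/u_i)^2/\sum(\kappa_i/u_i)^2$. This lies strictly
  between $1$ and $\rho$, because $u\ne\kappa$. As in Lemma
  \ref{lem:caps}, we obtain finitely many forms $\ell_j$ with positive
  integer coefficients, and rational numbers $1<t_j<\rho$, such that the
  corresponding sets $\{\phi_j<t_j\}$ cover $U$ and $\phi_j>t_j$ on $S$.

  Take $N\ge3$ so large that $\lambda_j=Nt_j$ is less than $N\rho-1$ for
  all $j$. Let $\Gamma_j$ be a general rational curve with
  $x.\Gamma_j=\ell_j(x)$. These curves are smooth and disjoint, and
  $\psi_{\Gamma_j}=N\phi_j$. So Theorem \ref{thm:blowup} applies. The
  pushforward of a K\"ahler class is big, so it lies in $\R^\rho_{>0}$.
  Conversely every ample $\alpha$ is the image of the class
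  $\alpha-\epsilon\sum E_{ji}$, which is ample for small $\epsilon>0$.
\end{proof}

\begin{thm}\label{thm:threefold}
  Every non-empty finite simplicial complex is homeomorphic to a retract
  of $\CC(X)$ for some projective threefold $X$ with negative first
  Chern class. Moreover $X$ has a class $L\in\CC(X)$ such that
  $L+tK_X\notin\CC(X)$ for some $t>0$.
\end{thm}
\begin{proof}
  Call the complex $\Sigma$. Let $R$ be a smooth rational surface with
  $b_2(R)>2\dim\Sigma$ and let $\beta$ be an ample divisor on $R$. Put
  $Z=\PP^1\times R$ and $\kappa=F+\beta$, where $F$ is the class of
  $\{\mathrm{pt}\}\times R$. For an ample class $\alpha=xF+\gamma$,
  $$c_Z(\alpha)=\frac1x+\frac{2\beta.\gamma}{\gamma^2}.$$
  Write $\gamma=y\beta+v$ with $v.\beta=0$. Then
  $$\frac{\gamma^2}{2\beta.\gamma}=\frac y2+\frac{v^2}{2y\beta^2}.$$
  By the Hodge index theorem $v^2$ is negative definite. So this
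  function is concave, and is linear only along rays through the origin.
  The function $(x,z)\mapsto(1/x+1/z)^{-1}$ has the same two properties
  and is strictly increasing in each variable. It follows that $1/c_Z$
  also has these two properties.

  For an ample class $u=x_0F+\gamma_0$, let $\ell_u$ be minus the
  differential of $c_Z$ at $u$. Explicitly,
  $$\ell_u(xF+\gamma)=\frac{x}{x_0^2}+h_u.\gamma,\qquad
  h_u=\frac2{\gamma_0^2}
  \Big(\frac{2\beta.\gamma_0}{\gamma_0^2}\gamma_0-\beta\Big).$$
  The homogeneous function $1/c_Z$ lies below its tangent plane at $u$.
  Hence
  \begin{equation}\label{eq:tangent}
    c_Z(\alpha)\frac{\ell_u(\alpha)}{\ell_u(\kappa)}\ge
    \frac{c_Z(u)^2}{\ell_u(\kappa)},
  \end{equation}
  with equality exactly when $\alpha$ is proportional to $u$.

  Let $\alpha_0=F+10\beta$. For $u=\alpha_0$ the class $h_u$ is a
  positive multiple of $\beta$, and the right side of \eqref{eq:tangent}
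  is $24/17$. Also $\kappa$ and $\alpha_0$ are represented by product
  forms with relative eigenvalues $1,\frac1{10},\frac1{10}$, whose trace
  on any proper subspace is at most $c_Z(\alpha_0)-\frac1{10}$. Let $B$
  be a small closed ball around $\alpha_0$ in the affine hyperplane
  $\mathcal A=\{\alpha.\kappa^2=\alpha_0.\kappa^2\}$, containing no
  multiple of $\kappa$. By continuity we may assume that for all $u\in
  B$ the class $h_u$ is ample and the right side of \eqref{eq:tangent}
  lies in $(1,2)$. Perturbing the form representing $\alpha_0$, we may
  also assume that (a) holds on $B$.

  If $u\in B$ is rational, then a multiple of $\ell_u$ is given by
  intersection with a smooth curve. Indeed, take a smooth curve
  $D\subset R$ whose class is a multiple of $h_u$, and then a general
  very ample divisor of suitable bidegree on $\PP^1\times D$. Finitely
  many such curves can be made disjoint, by choosing the curves $D$ to
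  be distinct and applying general automorphisms of $\PP^1$.

  Embed $\Sigma$ as a polyhedron $S$ in the interior of $B$. Choose an
  open neighbourhood $\Omega$ of $S$ in the interior of $B$ that
  retracts onto $S$, and put $U=B\setminus\Omega$. By
  \eqref{eq:tangent} and the argument of Lemma \ref{lem:caps}, there are
  curves $\Gamma_j$ as above and rational numbers $1<\lambda_j<2$
  satisfying (b) and (c). Let $X$ be the threefold given by Theorem
  \ref{thm:blowup}.

  Applying $\Pi$ and rescaling defines a continuous map
  $\overline\Pi\colon\CC(X)\to\mathcal A\setminus U$. The target is the
  disjoint union of the open sets $\Omega$ and $\mathcal A\setminus B$,
  so it retracts onto $S$. Since $\overline\Pi\circ\tau=\mathrm{id}$,
  the set $\tau(S)$ is a retract of $\CC(X)$ homeomorphic to $\Sigma$.

  Finally, $\overline\Pi(K_X)$ lies in $\mathcal A\setminus B$. So any
  $L\in\tau(S)$ lies in a different component of $\CC(X)$ from $K_X$,
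  and the segment joining them leaves $\CC(X)$.
\end{proof}

\section{The J-flow}\label{sec:flow}

The J-flow in a K\"ahler class $L$, with reference form in the class
$\chi$, converges if and only if $L$ is J-stable \cite{SW,Ch}. On a
surface it converges in every K\"ahler class when every big class is
K\"ahler. In general Sj\"ostr\"om Dyrefelt shows that the classes on a
surface in which it converges form a star-shaped set \cite{SD}. Neither
statement extends to higher dimensions.

\begin{cor}
  For any disjoint compact sets $S,U\subset\Delta$ there is a pair
  $(Y,\chi)$, with K\"ahler cone and big cone both equal to
  $\R^\rho_{>0}$, such that the J-flow converges in every class of $S$
  and in no class of $U$. There is also a threefold on which the set of
  classes where the J-flow converges is disconnected.
\end{cor}
\begin{proof}
  The first statement is Theorem \ref{thm:J} with Lemma \ref{lem:Y}. For
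  the second take the threefold $Y$ from the proof of Theorem
  \ref{thm:blowup}, with the data of Theorem \ref{thm:threefold}. The
  J-stable classes include $\chi$ and $\tau(S)$, and these are separated
  by the cone over $\widetilde U$.
\end{proof}

\begin{rmk}
  Under the K\"ahler-Ricci flow a class moves along the ray $L+tK_X$. So
  on the threefolds of Theorem \ref{thm:threefold}, the flow can start
  from a cscK metric and pass through classes that contain none, before
  converging after rescaling to the K\"ahler-Einstein metric.
\end{rmk}

\begin{rmk}
  Our theorems prescribe $\CC(X)$ on $S\cup U$, which can fill out as
  much of $\Delta$ as we like. They do not locate its boundary exactly.
  We also do not know whether the position of $K_X$ can be prescribed in
  Theorem \ref{thm:main} itself, without the extra classes used in
  Theorem \ref{thm:canonical}.
\end{rmk}

\end{document}
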